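\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{porism*}{Porism}
\newtheorem*{cor*}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Symplectic Brunn--Minkowski without convexity]
{The symplectic Brunn--Minkowski inequality without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Brunn--Minkowski inequality for the Ekeland--Hofer capacities of arbitrary non-empty subsets of $\C^n$, removing the convexity hypothesis from a theorem of Artstein-Avidan and Ostrover.
The argument adds loops whose positive-frequency parts point in the same direction, since symplectic area obeys a reversed triangle inequality on such pairs.
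\end{abstract}

\maketitle

Artstein-Avidan and Ostrover proved a Brunn--Minkowski inequality for the first Ekeland--Hofer capacity of convex bodies, and they left open whether it holds for more general sets \cite[\S1.4]{AO}.
We show that it holds for all sets, as the first case of an inequality for the whole sequence $c_1 \le c_2 \le \cdots$ of Ekeland--Hofer capacities:

\begin{thm*}
If $X, Y \subset \C^n$ are non-empty and $k, l \ge 1$, then the Minkowski sum $X+Y$ satisfies
\[
\sqrt{c_{k+l-1}(X+Y)} \;\ge\; \sqrt{c_k(X)} + \sqrt{c_l(Y)}.
\]
\end{thm*}

\begin{proof}
We first recall the definition of $c_k$ from \cite{EH2}.
Let $E$ be the real Hilbert space of loops $x(t) = \sum_{j \in \Z} e^{2\pi i j t} x_j$ in $\C^n$ for which $\|x\|^2 = |x_0|^2 + 2\pi \sum |j|\,|x_j|^2$ is finite.
It splits as $E^- \oplus E^0 \oplus E^+$ according to the sign of the frequency $j$, and $S^+$ denotes the unit sphere of $E^+$.
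The words \emph{invariant} and \emph{equivariant} refer to the circle action that shifts $t$.
For bounded, non-empty $X$, let $\cH(X)$ consist of the smooth functions $H \colon \C^n \to [0,\infty)$ that vanish near the closure of $X$ and equal $\mu |z|^2$ outside a compact set, for some $\mu \in (\pi,\infty) \setminus \pi\Z$.
We call these functions \emph{Hamiltonians}.
The symplectic area and the action of a loop are
\[
a(x) = \tfrac12 \|x^+\|^2 - \tfrac12 \|x^-\|^2
\qquad \text{and} \qquad
\cA_H(x) = a(x) - \int_0^1 H(x(t))\,dt.
\]
Let $\Gamma$ be the group of homeomorphisms of $E$ of the form
\[
h(x) = e^{\gamma^+(x)} x^+ + x^0 + e^{\gamma^-(x)} x^- + K(x).
\]
Here $\gamma^\pm \colon E \to \R$ are continuous, invariant, and bounded, and $K \colon E \to E$ is continuous and equivariant with precompact image.
In addition, for some $\rho > 0$, all three vanish wherever $a(x) \le 0$ or $\|x\| \ge \rho$.
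Let $\ind$ denote the Fadell--Rabinowitz index \cite{FR}, normalized so that $\ind \emptyset = 0$ and $\ind S^{2m-1} = m$.
We use just two of its properties.
An equivariant map $A \to B$ forces $\ind A \le \ind B$, and $\ind (A \cup B) \le \ind A + \ind B$ for invariant open subsets $A, B$ of a sphere.
One sets
\[
c_k(H) = \inf \Bigl\{ \sup_\xi \cA_H \;:\; \xi \subset E \text{ is invariant and } \ind\bigl(\xi \cap h(S^+)\bigr) \ge k \text{ for all } h \in \Gamma \Bigr\}
\]
and $c_k(X) = \inf \{ c_k(H) : H \in \cH(X)\}$.
For an unbounded set, one takes the supremum over its bounded subsets.
The capacities are monotone under inclusion, invariant under symplectomorphisms of $\C^n$, and quadratic under dilation.

We will compute $c_k(H)$ using trigonometric polynomials.
Let $V_N \subset E$ consist of the loops with frequencies in $[-N,N]$, let $W_N = V_N \cap E^+$, and let $S_N$ be the unit sphere of $W_N$.
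A \emph{test map of order $N$} is a continuous equivariant map $f \colon S_N \to V_N$ whose component $f^+$ misses $0$ and is equivariantly homotopic to the inclusion within $W_N \setminus \{0\}$.
We say that $f$ \emph{certifies} $(H,k,c)$ if
\[
\ind \{ u \in S_N : \cA_H(f(u)) < c \} < k.
\]
Proposition~\ref{prop:test} shows that lower bounds for $c_k(H)$ amount to uniformly bounded certificates of arbitrarily high order.

Now consider the sets in the theorem.
We may assume that they are bounded.
Since $X+Y$ contains translates of both, we may also assume that $c_k(X)$ and $c_l(Y)$ are positive.
Fix $0 < \alpha < c_k(X)$ and $0 < \beta < c_l(Y)$, put $c = (\sqrt{\alpha} + \sqrt{\beta})^2$, and let $H \in \cH(X+Y)$.
It suffices to prove that $c_{k+l-1}(H) \ge c$.

Choose bounded open neighborhoods $X'$ and $Y'$ of the closures of $X$ and $Y$ such that $H$ vanishes on $X'+Y'$, and let $r_0$ bound the norms of their points.
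Choose $C_0$ so that $H(z+z') \le C_0(1+|z|^2+|z'|^2)$ everywhere.
Take $F \in \cH(X)$ and $G \in \cH(Y)$ that exceed $C_0(1+r_0^2+|z|^2)$ outside $X'$ and $Y'$, respectively.
Then
\begin{equation}\label{eq:ham}
H(z+z') \le F(z) + G(z') \qquad \text{for all } z, z' \in \C^n.
\end{equation}
By Proposition~\ref{prop:test}(1), there is a constant $b$ such that, for every large $N$, there are test maps $f$ and $g$ of order $N$ and of norm at most $b$ that certify $(F,k,\alpha)$ and $(G,l,\beta)$.
Thus the open sets
\[
B_f = \{\cA_F \circ f < \alpha\} \qquad \text{and} \qquad B_g = \{\cA_G \circ g < \beta\}
\]
have index at most $k-1$ and $l-1$.
Choose $L > 0$ so that $\cA_H(x) + L^2/4 \ge c$ whenever $\|x\| \le 2b$.
Fix $0 < \eps < c/2$.
By Lemma~\ref{lem:tail}, for every large $N$ we also have
\begin{equation}\label{eq:tail}
\cA_H(x+\eta) \ge \cA_H(x) + \tfrac14 \|\eta\|^2 - \eps
\end{equation}
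whenever $x \in V_N$ has norm at most $2b$ and $\eta \in E^+$ is orthogonal to $W_N$.
Fix such an $N$, and define $p, q \colon S_N \to S_N$ by $p = f^+/\|f^+\|$ and $q = g^+/\|g^+\|$.

The basic estimate concerns the sum of two loops $x = f(u)$ and $y = g(v)$ with $u \notin B_f$ and $v \notin B_g$.
Since $F, G \ge 0$, we have $\|x^+\|^2 \ge 2\alpha + \|x^-\|^2$ and $\|y^+\|^2 \ge 2\beta + \|y^-\|^2$.
The Cauchy--Schwarz inequality in $\R^2$ then gives $\|x^+\|\,\|y^+\| \ge 2\sqrt{\alpha\beta} + \|x^-\|\,\|y^-\|$.
Moreover,
\[
a(x+y) - a(x) - a(y) = \|x^+\|\,\|y^+\| \bigl(1 - \tfrac12 \|p(u)-q(v)\|^2\bigr) - \langle x^-, y^- \rangle.
\]
Together with \eqref{eq:ham}, these facts yield
\begin{equation}\label{eq:sum}
\cA_H\bigl(f(u)+g(v)\bigr) \ge c - \tfrac12 b^2 \|p(u)-q(v)\|^2
\qquad \text{for } u \notin B_f,\ v \notin B_g.
\end{equation}

We therefore wish to add $f(u)$ to $g(v)$ only when $p(u)$ is close to $q(v)$.
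To obtain a test map, we use high frequencies both to supply the parameter $v$ and to record the mismatch between $p(u)$ and $q(v)$.
Take an equivariant homotopy $q_r \colon S_N \to S_N$, $r \ge 0$, that equals $q$ for $r \le 1$ and the identity for $r \ge 2$.
Extend $q$ to $W_N$ by $q(rv) = r\,q_r(v)$.
Let $\lambda \colon [0,\infty) \to [0,1]$ be continuous, equal to $1$ on $[0,1]$, and equal to $0$ on $[2,\infty)$.
Define
\[
m \colon S_N \times W_N \to W_N, \qquad m(u,w) = q(w) - \lambda(\|w\|)\, p(u).
\]
Then $m(u,w) = w$ for $\|w\| \ge 2$.
Comparing the norms of the two terms shows that $m(u,w) = 0$ exactly when $\|w\| = 1$ and $q(w) = p(u)$.

To move $m$ into high frequencies equivariantly, write $u_1(t), \dots, u_n(t)$ for the complex coordinates of $u \in S_N$ and form the scalar trigonometric polynomial
\begin{equation}\label{eq:carrier}
\theta_u(t) = \sum_{\nu=1}^n u_\nu(t)^{(N+1)^\nu}.
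\end{equation}
The $\nu$-th summand has frequencies in $[(N+1)^\nu, N(N+1)^\nu]$.
These intervals are disjoint, so $\theta_u$ is not the zero polynomial.
Put $N' = (N+1)^{n+1}$, and let $D$ be the orthogonal complement of $W_N$ in $W_{N'}$.
Pointwise multiplication by $\theta_u$ is an injective linear map $W_N \to D$.
Hence each pair $(u,\eta) \in S_N \times D$ determines a unique decomposition
\[
\eta = \theta_u w + \eta', \qquad w \in W_N, \quad \eta' \perp \theta_u W_N,
\]
and $w$ and $\eta'$ are continuous, equivariant functions of $(u,\eta)$.
Set
\[
M \colon S_N \times D \to D, \qquad M(u,\eta) = \theta_u\, m(u,w) + \eta'.
\]
The difference $M - \eta$ is bounded, so $M$ is proper.
On its zero set we have $\|w\| = 1$ and $q(w) = p(u)$.
Consequently, there is $\delta > 0$ such that, wherever $\|M\| \le 2\delta$, the unit vector $v = w/\|w\|$ is defined and
\begin{equation}\label{eq:close}
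\tfrac12 b^2 \|p(u)-q(v)\|^2 \le \eps.
\end{equation}
Define
\[
\Phi(u,\eta) = \lambda\bigl(\|M\|/\delta\bigr) \bigl(f(u)+g(v)\bigr) + \frac{L\,M}{\max(\|M\|,\delta)} \;\in\; V_N \oplus D,
\]
reading the first term as $0$ when $\|M\| \ge 2\delta$.
The map $(u,\eta) \mapsto (u+\eta)/\|u+\eta\|$ identifies $S_N \times D$ with $S_{N'} \setminus D$.
Because $M - \eta$ is bounded, $\Phi$ extends continuously over $S_{N'} \cap D$ by $s \mapsto Ls$.

We claim that $\Phi$ is a test map of order $N'$.
Consider the four maps
\[
\Phi^+, \qquad \frac{p(u)+M}{\|u+\eta\|}, \qquad \frac{p(u)+\eta}{\|u+\eta\|}, \qquad \frac{u+\eta}{\|u+\eta\|}.
\]
The last three extend by the inclusion over $S_{N'} \cap D$.
The straight-line homotopy between the first two misses $0$.
Indeed, where $M \ne 0$, their $D$-components are positive multiples of $M$.
Where $M = 0$, both maps are positive multiples of $p(u)$, and at $s \in S_{N'} \cap D$, both are positive multiples of $s$.
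The second map is joined to the third by a straight line, and the third is joined to the fourth by a homotopy of $p$ to the identity of $S_N$.
These two homotopies fix $S_{N'} \cap D$ and have non-zero $W_N$-component elsewhere.
The claim follows.

Finally, we estimate the action along $\Phi$.
Where $\|M\| \ge \delta$, and on $S_{N'} \cap D$, the $D$-component of $\Phi$ has norm $L$, so \eqref{eq:tail} gives $\cA_H \circ \Phi \ge c - \eps$.
Where $\|M\| < \delta$, the inequalities \eqref{eq:tail}, \eqref{eq:sum}, and \eqref{eq:close} give $\cA_H \circ \Phi \ge c - 2\eps$ unless $u \in B_f$ or $v \in B_g$.
Thus
\[
\{\cA_H \circ \Phi < c-2\eps\} \;\subset\; \{\|M\| < \delta,\ u \in B_f\} \cup \{\|M\| < \delta,\ v \in B_g\}.
\]
The two open sets on the right map equivariantly to $B_f$ and $B_g$, so their union has index at most $k+l-2$.
In other words, $\Phi$ certifies $(H,k+l-1,c-2\eps)$.
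Its norm is at most $2b+L$, a bound independent of $N$.
Proposition~\ref{prop:test}(2) gives $c_{k+l-1}(H) \ge c - 2\eps$, and we let $\eps \to 0$.
\end{proof}

The sets entered the argument only through \eqref{eq:ham} and the inequalities $\alpha < c_k(F)$ and $\beta < c_l(G)$.
Since $c_k(F)$ and $c_l(G)$ are always positive \cite{EH2}, we have also obtained a functional inequality:

\begin{porism*}
If Hamiltonians $F$, $G$, and $H$ satisfy $H(z+z') \le F(z)+G(z')$ for all $z, z' \in \C^n$, then $\sqrt{c_{k+l-1}(H)} \ge \sqrt{c_k(F)} + \sqrt{c_l(G)}$.
\qed
\end{porism*}

The ball $B(r) = \{|z| < r\}$ and the cylinder $Z(r) = \{|z_1| < r\}$ both have $c_1 = \pi r^2$.
The case $k = l = 1$ of the theorem therefore extends Gromov's non-squeezing theorem \cite{Gromov} to sums:

\begin{cor*}
Let $\psi_1$ and $\psi_2$ be symplectomorphisms of $\C^n$.
If a symplectomorphism of $\C^n$ carries $\psi_1(B(r_1)) + \psi_2(B(r_2))$ into $Z(R)$, then $R \ge r_1+r_2$.
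\qed
\end{cor*}

\section{Test maps.}

It remains to justify the passage between the group $\Gamma$ and test maps.

\begin{prop}\label{prop:test}
Let $H$ be a Hamiltonian, let $k \ge 1$, and let $c > 0$.
\begin{enumerate}
\item If $c < c_k(H)$, then there is a constant $b$ such that, for every large $N$, some test map of order $N$ and of norm at most $b$ certifies $(H,k,c)$.
\item If there is a constant $b$ for which such a test map exists for infinitely many $N$, then $c \le c_k(H)$.
\end{enumerate}
\end{prop}

The first part follows by truncating Fourier series.
The second takes more care, since a test map need not be injective and must be promoted to a homeomorphism of $E$.
We prepare for it with three lemmas.
The first is a standard estimate, which says that the Hamiltonian barely affects high frequencies.

\begin{lem}\label{lem:tail}
The functional $\cA_H$ is Lipschitz on bounded subsets of $E$.
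Moreover, there is a constant $C = C(H)$ such that
\[
\cA_H(x+\eta) \ge \cA_H(x) + \tfrac14 \|\eta\|^2 - C(1+\|x\|)^2/N
\]
whenever $N \ge C$, the loop $x \in E$ has $x^+ \in W_N$, and $\eta \in E^+$ is orthogonal to $W_N$.
\end{lem}

\begin{proof}
Choose $C_1$ with $|\nabla H(z)| \le C_1(1+|z|)$.
For all $x, \eta \in E$,
\[
\int_0^1 |H(x+\eta)-H(x)|\,dt \le C_1 \bigl(1+\|x\|_{L^2}+\|\eta\|_{L^2}\bigr) \|\eta\|_{L^2}.
\]
Since $\|\cdot\|_{L^2} \le \|\cdot\|$, the first assertion follows.
Under the hypotheses of the second, we have $a(x+\eta) = a(x) + \frac12\|\eta\|^2$ and $\|\eta\|_{L^2} \le \|\eta\|/\sqrt{N}$.
The integral is then at most
\[
2C_1^2(1+\|x\|)^2/N + \bigl(\tfrac18 + C_1/N\bigr) \|\eta\|^2,
\]
so we may take $C = \max(2C_1^2, 8C_1)$.
\end{proof}

Very negative frequencies provide enough room to approximate a test map by an embedding.

\begin{lem}\label{lem:isotopy}
Let $f$ be a test map of order $N$ with $a \circ f > 0$, and let $\eps > 0$.
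For some $J \ge N$, the space $U$ of loops with frequencies in $[-J,N]$ admits an equivariant isotopy $\varphi_\tau$, $0 \le \tau \le 1$, such that
\begin{enumerate}
\item $\varphi_0$ is the identity,
\item the isotopy is supported in a compact subset of $U \cap \{a > 0\}$, and
\item $\|\varphi_1 - f\| < \eps$ on $S_N$.
\end{enumerate}
\end{lem}

\begin{proof}
Shrinking $f^0 + f^-$ to zero keeps $a$ positive.
Hence the inclusion of $S_N$ is equivariantly homotopic to $f$ within the open set $V_N \cap \{a>0\}$.
Approximate this homotopy by a smooth one with the same initial map, and average over the circle.
We obtain a smooth equivariant homotopy $f_\tau$ in that open set, starting at the inclusion, with $\|f_1 - f\| < \eps/2$.

Fix a non-zero vector $z_0 \in \C^n$.
With $\theta_u$ as in \eqref{eq:carrier} and $N' = (N+1)^{n+1}$, define a smooth equivariant map on $S_N$ by
\[
\iota(u) = \overline{\theta_u z_0 + \theta_u^{N'} u}.
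\]
Its values have frequencies in $[-J,-N-1]$ for some $J$, so they are orthogonal to $V_N$.
The frequencies of $\theta_u z_0$ are less than $N'$, while those of $\theta_u^{N'} u$ are greater.
Thus $\iota(u)$ determines both $\theta_u$ and $\theta_u^{N'} u$, and hence $u$.
Likewise, if the derivative of $\iota$ kills a tangent vector $\dot u$, then so does the derivative of $u \mapsto \theta_u$.
This leaves $\theta_u^{N'} \dot u = 0$, so $\dot u = 0$.
Therefore $\iota$ is an embedding.

For small $\sigma > 0$, the maps $f_\tau + \sigma\tau\iota$ form a smooth family of equivariant embeddings of $S_N$ in $U \cap \{a>0\}$.
The family starts at the inclusion and ends within $\eps$ of $f$.
Extend its velocity to a time-dependent vector field with compact support in $U \cap \{a>0\}$, and average this field over the circle.
The averaged field still extends the velocity, and its flow is the required isotopy.
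\end{proof}

We now extend this isotopy to $E$, while stretching the frequencies above $N$.

\begin{lem}\label{lem:extend}
Given $\varphi_\tau$ as in Lemma~\ref{lem:isotopy}, there is a continuous function $\chi \colon [0,\infty) \to [0,1]$ with $\chi(0) = 1$ that has the following property.
For every $R \ge 1$, some $h \in \Gamma$ satisfies
\[
h(x+\eta) = \varphi_{\chi(\|\eta\|)}(x) + R\eta
\]
for all $x+\eta \in S^+$ with $x \in W_N$ and $\eta \perp W_N$.
\end{lem}

\begin{proof}
Let $T$ be the support of the isotopy, and choose $0 < \kappa \le 1/2$ so that $a \ge \kappa$ on $T$.
Take any $\chi$ with $\chi(0) = 1$ that vanishes on $[\sqrt{\kappa},\infty)$.
The formula
\[
h_1(x+\eta) = \varphi_{\chi(\|\eta\|)}(x) + \eta \qquad (x \in U,\ \eta \perp U)
\]
defines an equivariant homeomorphism of $E$.
It differs from the identity by a bounded map into the finite-dimensional space $U$.
It moves $x+\eta$ only if $x \in T$ and $\|\eta\|^2 < \kappa$, and these points form a bounded set on which $a \ge \kappa/2$.
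Hence $h_1 \in \Gamma$.
Furthermore, $a \ge \kappa$ on $h_1(S^+)$: either $x \notin T$ and the point stays on $S^+$, or $\varphi_{\chi(\|\eta\|)}(x) \in T$ and $a(\eta) \ge 0$.

Let $Q$ be the orthogonal projection onto the frequencies above $N$, and let $\rho = R \sup_{S^+} \|h_1\|$.
Choose an invariant Lipschitz function $\zeta \colon E \to [0,1]$ that equals $1$ where $a(y) \ge \kappa$ and $\|y\| \le \rho$, and that vanishes where $a(y) \le 0$ or $\|y\| \ge \rho+1$.
The vector field $\zeta(y)\,Qy$ is bounded and Lipschitz.
Its flow for time $\log R$ has the form
\[
h_2(y) = y + (e^{\gamma(y)}-1)\,Qy = e^{\gamma(y)} y^+ + y^0 + y^- + (1-e^{\gamma(y)})(y^+ - Qy),
\]
where $\gamma(y)$ is the integral of $\zeta$ along the trajectory of $y$.
The last term takes values in a bounded subset of $W_N$, and $\gamma$ vanishes wherever $\zeta$ does.
Hence $h_2 \in \Gamma$.
The flow does not decrease $a$, and it multiplies norms by at most $R$.
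Thus $\zeta = 1$ along each trajectory that starts in $h_1(S^+)$, and $h = h_2 \circ h_1$ has the stated form.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
(1) Choose $c < c' < c_k(H)$.
The set $\xi = \{\cA_H \le c'\}$ cannot compete in the definition of $c_k(H)$, so there is $h \in \Gamma$ for which
\[
B' = \{ s \in S^+ : \cA_H(h(s)) \le c' \}
\]
has index less than $k$.
Let $\gamma^\pm$, $K$, and $\rho \ge 1$ be the data of $h$.
On the shell $\Sigma = \{x \in E^+ : 1 \le \|x\| \le \rho\}$, we have $h(x) = e^{\gamma^+(x)} x + K(x)$.

We claim that $\|h(x)^+\|$ is bounded away from zero on $\Sigma$.
If not, take a sequence in $\Sigma$ along which it tends to zero and along which $\gamma^+$ and $K$ converge.
The sequence itself then converges to some $x \in \Sigma$ with $h(x)^+ = 0$.
Since $a(h(x)) \le 0$, the point $h(x)$ is fixed by $h$.
Injectivity gives $h(x) = x$, which contradicts $x^+ \ne 0$.

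Let $\pi_N$ be the orthogonal projection onto $V_N$.
On $\Sigma \cap W_N$ we have $h - \pi_N h = (1-\pi_N)K$, which tends uniformly to zero because $K$ has precompact image.
For large $N$, the maps $u \mapsto (\pi_N h(ru))^+$, $1 \le r \le \rho$, therefore miss $0$ on $S_N$.
The last of them is $u \mapsto \rho u$.
Hence the restriction $f$ of $\pi_N h$ to $S_N$ is a test map, and its norm is at most $b = \sup_{S^+} \|h\|$.
Since $\cA_H$ is Lipschitz on bounded sets, $\{\cA_H \circ f < c\} \subset B'$ for large $N$.
Thus $f$ certifies $(H,k,c)$.

(2) Fix $\eps > 0$, and let $C$ be as in Lemma~\ref{lem:tail}.
Choose one of the given test maps $f$ whose order satisfies $N \ge C$ and $C(b+2)^2/N \le \eps$.
Put $B = \{\cA_H \circ f < c\}$, so that $\ind B < k$.
Multiply $f^-$ by a continuous function of $a \circ f$, with values in $[0,1]$, that equals $0$ where $a \circ f \le 0$ and equals $1$ where $a \circ f \ge c$.
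The result is a test map of norm at most $b$ along which $a$ is positive.
It agrees with $f$ outside $B$, because $\cA_H \le a$.
Applying Lemma~\ref{lem:isotopy} to it, we find an isotopy with $\|\varphi_1\| < b+1$ on $S_N$ and $\cA_H \circ \varphi_1 > c - \eps$ on the compact set $S_N \setminus B$.

Take $\chi$ from Lemma~\ref{lem:extend}.
For $s = x+\eta \in S^+$, decomposed as in that lemma, write $y(s) = \varphi_{\chi(\|\eta\|)}(x)$.
The map $y$ is bounded, and $y(s) - \varphi_1(x/\|x\|)$ tends uniformly to zero as $\|\eta\| \to 0$.
Hence there is $0 < \delta < 1$ such that
\[
\|y(s)\| \le b+1 \quad \text{and} \quad \cA_H(y(s)) > c-\eps
\qquad \text{whenever } \|\eta\| \le \delta \text{ and } x/\|x\| \notin B.
\]
At these points, Lemma~\ref{lem:tail} gives $\cA_H(y(s)+R\eta) > c - 2\eps$ for every $R$.
At the points with $\|\eta\| \ge \delta$, it gives $\cA_H(y(s)+R\eta) \ge R^2\delta^2/4 - C'$, where $C'$ is independent of $s$ and $R$.
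Choose $R \ge 1$ so that this last bound exceeds $c$, and let $h \in \Gamma$ be the corresponding element from Lemma~\ref{lem:extend}.
Then $s \mapsto x/\|x\|$ maps the set
\[
\{ s \in S^+ : \cA_H(h(s)) \le c-2\eps \}
\]
equivariantly into $B$, so this set has index less than $k$.
Consequently, no set $\xi$ competing in the definition of $c_k(H)$ lies in $\{\cA_H \le c-2\eps\}$.
We conclude that $c_k(H) \ge c-2\eps$ for every $\eps > 0$.
\end{proof}

\section{Discussion.}

Brunn and Minkowski proved their volume inequality for convex bodies, and Lusternik extended it to non-convex sets in 1935.
Gardner's survey \cite{Gardner} describes this history.
In 1989 and 1990, Ekeland and Hofer introduced their capacities, which are defined for every subset of $\C^n$ \cite{EH1,EH2}.

In 2007, Artstein-Avidan and Ostrover proved the case $k = l = 1$ of the theorem for convex bodies \cite{AO}.
They also treated Firey's $p$-sums and characterized equality.
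Their proof uses Clarke's dual action principle \cite{Clarke} to write $\sqrt{c_1}$ as a minimum of expressions that are linear in the support function.
Support functions add under Minkowski summation, and the inequality follows.
A support function sees only the convex hull, however, so the method does not reach non-convex sets.
They observed that the inequality persists for a large class of planar sets, where capacity is area.
Jin and Lu later carried the dual method over to variants of the capacity, again for convex bodies \cite{JL}.

In 2020, Kerman and Liang considered the higher capacities of Gutt and Hutchings \cite{GH}, which are Floer-theoretic counterparts of the $c_k$.
They showed that the Brunn--Minkowski inequality fails for convex bodies when a single index $k > 1$ appears in all three terms \cite{KL}.
In 2026, Chen established inequalities of Brunn--Minkowski type for the full sequence of Gutt--Hutchings capacities of $p$-sums of convex domains \cite{Chen}.
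He transfers them to the $c_k$ through a comparison of Gutt and Ramos \cite{GR}.
These are the closest results to ours, and we claim no novelty in the convex case.
Our proof uses none of them.

The inequality for $p$-sums also survives without convexity.
For $1 < p < \infty$, Lutwak, Yang, and Zhang \cite{LYZ} extended Firey's sum to arbitrary sets by
\[
X +_p Y = \bigcup_{0 \le t \le 1} \bigl( (1-t)^{1-1/p} X + t^{1-1/p}\, Y \bigr).
\]
Applying the theorem to each member of this union and maximizing over $t$, as they do for volume, gives
\[
c_{k+l-1}(X +_p Y)^{p/2} \ge c_k(X)^{p/2} + c_l(Y)^{p/2}.
\]

Neither the constant nor the index in the theorem can be improved in general.
Recall that $c_k$ of the ellipsoid $\{\sum |z_j|^2/r_j^2 \le 1\}$ is the $k$-th smallest of the positive integer multiples of the areas $\pi r_j^2$, counted with repetition \cite{EH2}.
Let $n \ge k+l-1$ and $1/2 < \sigma < 1$.
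Let $X$ be the ellipsoid with squared radii $r_j^2 = \sigma$ for $j < k$, and let $Y$ be the one with squared radii $s_j^2 = \sigma$ for $k \le j \le k+l-2$, all other radii being $1$.
Then $c_k(X) = c_l(Y) = \pi$.
By the Cauchy--Schwarz inequality, $X+Y$ lies in the ellipsoid with squared radii $2(r_j^2+s_j^2)$.
Hence $c_{k+l-1}(X+Y) \le 4\pi$, so equality holds in the theorem, while every earlier capacity of $X+Y$ is less than $4\pi$.

Several ingredients of our argument have classical antecedents.
Inequality \eqref{eq:sum} is a form of the reversed triangle inequality for timelike vectors in Lorentz space.
The form $a$ has infinitely many positive directions, but it has only one on the subspace $E^- \oplus E^0 \oplus \R u$, and the condition $p(u) = q(v)$ places both loops in a subspace of this kind.
The index $k+l-1$ arises as it does in Weyl's inequality for the eigenvalues of a sum of Hermitian matrices \cite{Weyl}, with subadditivity of the index replacing a count of dimensions.
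Truncating the action functional to trigonometric polynomials goes back to Rabinowitz \cite{Rab}.
Trading the equation $p(u) = q(v)$ for extra variables is a device of Pontryagin--Thom type.
Here the circle acts on the high frequencies with the wrong weights for that purpose, and the multiplier $\theta_u$ corrects them.

The proof also applies with all equivariance conditions deleted, if one sets $\ind A = 1$ for every non-empty $A$.
It then gives the case $k = l = 1$ for the non-equivariant version of the capacity \cite{EH1}.
We have not determined the cases of equality for non-convex sets.
For convex bodies and $k = l = 1$, equality holds exactly when the two boundaries carry homothetic closed characteristics of least action \cite{AO}, and it is natural to ask whether equality for smooth star-shaped domains still forces a homothetic pair of closed characteristics.

\end{document}
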